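\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\Ext}{\mathcal Ext}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hd}{hd}
\numberwithin{equation}{section}

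\begin{document}

\title[Singular connections as limits of smooth ones]{Singular Hermitian--Yang--Mills Connections as Limits of Smooth Ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every admissible Hermitian--Yang--Mills connection on a ball, in any dimension and of any rank, is an Uhlenbeck limit of smooth Hermitian--Yang--Mills connections of the same rank on each smaller ball. If bubbling in complex codimension two is forbidden, the answer depends on the dimension. In dimension at most four, every admissible connection is still a limit after a trivial flat summand is added. This fails in every dimension at least five. The basic counterexample is the cone over $\Omega^2_{\PP^4}$, whose link is topologically trivial. The obstruction comes from a bubbling identity for isolated singularities which holds in all ranks and dimensions.
\end{abstract}

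\maketitle
\tableofcontents

\section{Introduction}

We study the converse of Uhlenbeck compactness for Hermitian--Yang--Mills (HYM) connections. A sequence of smooth HYM connections with bounded energy subconverges to an admissible HYM connection on a reflexive sheaf, together with a blow-up cycle of complex codimension two \cite{Nak,Tian,BS}. One might expect the connections obtained in this way to be special among all admissible ones. The main point of this paper is that, locally, they are not special at all: every admissible HYM connection occurs. Restrictions appear only if the blow-up cycle is required to vanish. Up to dimension four these restrictions disappear once a trivial summand is added. From dimension five on, there are restrictions which survive this stabilization and which topology does not detect.

The problem has three sources.

\begin{itemize}
\item Gauge-theoretic compactifications of moduli spaces are obtained by adding limits of smooth connections \cite{Tian,GSTW}. To describe their boundary, one has to know which local models can appear there.

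\item The structure theory of singular HYM connections, such as the work of Chen and Sun on tangent cones \cite{CS1,CS2} and the examples of Li \cite{Li1,Li2}, is developed for all admissible connections. It is natural to ask whether limits of smooth connections obey a better regularity theory.

\item X.~Chen \cite{Chen26a} studied the formation of point singularities in rank two on threefolds. For a family of bundles whose central fiber $\mathcal C$ has an isolated singularity, he proved
\begin{equation}\label{eq:chen}
 l\bigl(\Ext^1(\mathcal C,\cO)\bigr)=2\,l(\mathcal C^{**}/\mathcal C),
\end{equation}
and in \cite{Chen26b} he identified the resulting parity condition with a topological invariant. He also realized the minimal even singularity, and the cones over stable rank-two bundles on $\PP^2$ with $c_1=0$, as limits of smooth HYM connections. In those examples the limiting metric is the one supplied by a global construction on $\PP^3$. This leaves open what happens for a general singularity, for a given metric on it, and in other ranks and dimensions.
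\end{itemize}

The results are arranged as follows.

Section~\ref{sec:analysis} contains the analytic input. Theorem~\ref{thm:lift} says that if a reflexive sheaf is, outside codimension two, the limit of a family of vector bundles, then \emph{each} admissible HYM metric on it is a limit of smooth HYM metrics on these bundles, with bounded energy. The singular set may be arbitrary and may meet the boundary of the ball.

In Section~\ref{sec:weak} we show that every reflexive sheaf has such a family. This gives the first main result, Theorem~\ref{thm:weak}: every admissible HYM connection is locally an Uhlenbeck limit of smooth HYM connections of the same rank.

Sections~\ref{sec:low} and~\ref{sec:high} deal with limits without bubbling. Together, Theorem~\ref{thm:low} and Corollary~\ref{cor:high} give the second main result. The statement
\begin{quote}
\emph{every admissible HYM connection in complex dimension $n$ is locally a limit without bubbling, after adding a trivial flat summand,}
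\end{quote}
is true if and only if $n\le4$. The negative half rests on Theorem~\ref{thm:identity}. If $\cF$ has an isolated singularity and is a limit without bubbling, then there are integers $a_1,\dots,a_{n-1}\ge0$ such that
$$
 l\bigl(\Ext^q(\cF^*,\cO)\bigr)=a_q+a_{q+1},\qquad 1\le q\le n-2 .
$$
This is a counterpart of \eqref{eq:chen} for all ranks and dimensions, and for arbitrary sequences. For sums of Koszul syzygy sheaves it is the only stable obstruction (Theorem~\ref{thm:koszul}).

All results are local. We do not determine which singular connections are limits on a given compact manifold, nor the least flat summand needed in dimension four.

\subsection*{Notations and conventions}
Throughout, $\Omega\subset\C^n$ is a ball centered at the origin $o$, with an arbitrary K\"ahler metric $\omega$. We fix a smaller concentric ball $B\Subset\Omega$, and $\Delta$ is a disk with coordinate $t$. We shrink $\Omega$ and $\Delta$ freely, always keeping $\overline B\subset\Omega$. Coherent sheaves are then generated by finitely many sections, and holomorphic vector bundles on $\Omega$ and $\Omega\times\Delta$ are trivial by the Oka--Grauert principle. For a sheaf $\cE$ on $\Omega\times\Delta$, the restriction to $\Omega\times\{t\}$ is $\cE_t$. We write $l$ for length and $\hd$ for the maximum of the homological dimensions of the stalks. Codimensions are complex unless stated otherwise.

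A metric is HYM if $\Lambda_\omega F=0$. Other Einstein constants are reduced to this case by a conformal change using a K\"ahler potential. Let $\cF$ be a reflexive sheaf of rank $r$ on $\Omega$, with non-locally-free locus $\Sing\cF$. An \emph{admissible} HYM metric on $\cF$ is a smooth HYM metric $H$ on $\Omega\setminus\Sing\cF$ with curvature in $L^2_{\rm loc}(\Omega)$. Its Chern connection is denoted by $A$. The trivial flat connection of rank $k$ is $\vartheta_k$.

We say that $A$ is an \emph{Uhlenbeck limit of smooth HYM connections on $B$} if there are an analytic set $Z\supset\Sing\cF$ of codimension at least two, and smooth HYM connections $A_i$ on Hermitian bundles over $B$, such that
\begin{enumerate}
\item $\sup_i\int_B|F_{A_i}|^2<\infty$;
\item over each open set $U\Subset B\setminus Z$, the $A_i$ converge smoothly to $A$ after pulling back by bundle isometries.
\end{enumerate}
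We call $A$ a \emph{limit without bubbling} if one can take $Z=\Sing\cF$. This has the usual meaning. By \cite{Tian}, the energy lost along a subsequence is carried by a cycle of codimension two supported in $Z$, and the convergence is smooth outside the union of this cycle and $\Sing\cF$. Since $\Sing\cF$ has codimension at least three, limits without bubbling are exactly those for which no energy is lost.

\section{Prescribing the limit: from families of sheaves to families of connections}\label{sec:analysis}

\subsection{Main results}

\begin{defi}
An \emph{approximating family} for a reflexive sheaf $\cF$ on $\Omega$ consists of an analytic set $Z\subset\Omega$ of codimension at least two, a coherent sheaf $\cE$ on $\Omega\times\Delta$ which is locally free outside $Z\times\{0\}$, and an isomorphism $\cE_0\cong\cF$ over $\Omega\setminus Z$.
\end{defi}

\begin{thm}[Prescribed limits]\label{thm:lift}
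Let $(\cE,Z)$ be an approximating family for $\cF$.
\begin{enumerate}
\item The sheaf $\cF|_B$ carries an admissible HYM metric.
\item Let $H$ be any admissible HYM metric on $\cF$. For small $t\ne0$ there are smooth HYM metrics $H_t$ on $\cE_t|_B$, with uniformly bounded energy, such that $H_t\to H$ as $t\to0$, smoothly in local holomorphic frames of $\cE$ near $(B\setminus Z)\times\{0\}$.
\end{enumerate}
In particular, $A$ is an Uhlenbeck limit of smooth HYM connections on $B$. It is a limit without bubbling if $Z=\Sing\cF$.
\end{thm}

\begin{rmk}
\begin{itemize}
\item The degenerations studied in \cite{Chen26a} are approximating families for $\mathcal C^{**}$ with $Z=\{o\}$. Hence all the local smoothings constructed there are realized by HYM connections, for every admissible HYM metric on the limit.
\item The metrics $H_t$ solve Dirichlet problems. In general $Z$ meets $\partial B$, so the boundary values degenerate. We control this through the subharmonicity of norms of holomorphic sections, a tool which is also central in \cite{CS1,CS2}. The energy bound uses the Bott--Chern computation behind Donaldson's functional \cite{Don85,Sim}.
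\end{itemize}
\end{rmk}

We use the following known results.

\begin{enumerate}
\item[(F1)] For a holomorphic bundle near $\overline B$, every smooth Hermitian metric over $\partial B$ extends to a HYM metric which is smooth on $\overline B$ \cite[Theorem~1]{Don92}.
\item[(F2)] For a HYM metric, $|s|^2$ is subharmonic for every holomorphic section $s$. For two HYM metrics on a bundle of rank $r$, the function
$$
 \sigma(H,H')=\log\frac{\tr(H^{-1}H')+\tr(H'^{-1}H)}{2r}\ \ge 0
$$
is subharmonic, and vanishes only where $H=H'$ (see \cite[Lemma~3.1]{Sim}).
\item[(F3)] If a HYM metric on a trivial bundle and its inverse are bounded, then all its derivatives satisfy interior bounds depending only on these bounds and the geometry of the base. This is \cite[Proposition~1]{BS} followed by elliptic regularity.
\item[(F4)] A HYM metric on $\cF$ defined outside an analytic set of codimension at least two, with curvature in $L^2_{\rm loc}$, extends smoothly over the locus where $\cF$ is locally free. Local holomorphic sections of $\cF$ have locally bounded norm \cite[Theorem~2]{BS}.
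\end{enumerate}

\subsection{The Dirichlet solutions}
It is enough to bound the energy on compact subsets of $B$, since the result can then be applied to a slightly larger ball. Below, $C$ denotes constants independent of $t$.

Choose sections $s_1,\dots,s_N$ generating $\cE$, and a trivialization $\delta$ of the line bundle $(\bigwedge^r\cE)^{**}$. For $I=(j_1<\dots<j_r)$ write $s_{j_1}\wedge\dots\wedge s_{j_r}=g_I\delta$, and set
$$
 v=\log\sum_I|g_I|^2,\qquad v_t=v(\cdot,t).
$$
The function $v$ is plurisubharmonic, and it is smooth outside $Z\times\{0\}$. After rescaling $\delta$ we may assume $v\le0$. Outside $Z\times\{0\}$, let $q$ be the quotient metric induced by $\cO^N\to\cE$. Then
$$
 |s_j|_q\le1,\qquad |\delta|_q^2=e^{-v}.
$$

We need a smooth metric $K$ on $\cE$, outside $Z\times\{0\}$, such that
\begin{equation}\label{eq:bounds}
 |s_j|_K\le C,\qquad |\delta|_K\ge C^{-1}.
\end{equation}
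For part (1) of the theorem, take $K=e^{v/r}q$. For part (2) we also require $K=H$ over $t=0$, and we proceed as follows.

The restrictions of $s_j$ and $\delta$ to $(\Omega\setminus Z)\times\{0\}$ extend across $Z$, by reflexivity, to sections of $\cF$ and to a trivialization of $\det\cF$. By (F4), applied to $\cF$ and $\det\cF$, the metric $H$ satisfies \eqref{eq:bounds}. Near each point of $(\Omega\setminus Z)\times\{0\}$, extend $H$ to be independent of $t$ in a local frame. On a small enough neighborhood, \eqref{eq:bounds} holds with $C$ doubled. On $\{t\ne0\}$ use $e^{v/r}q$. Now glue by a partition of unity. The bounds persist, because $|s_j|^2$ is linear in the metric and $|\delta|^{2/r}$ is concave in it.

For $t\ne0$, let $H_t$ be the HYM metric on $\cE_t|_{\overline B}$ given by (F1), with boundary values $K_t$.

\begin{lem}\label{lem:compare}
On $\overline B$ we have
$$
 C^{-1}e^{v_t}q_t\le H_t\le Cq_t .
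$$
In case (2), $H$ satisfies the same inequalities on $\overline B\setminus Z$, with $t=0$.
\end{lem}

\begin{proof}
The functions $|s_j|^2_{H_t}$ are subharmonic and $\log|\delta|_{H_t}$ is harmonic. By the maximum principle, $H_t$ satisfies \eqref{eq:bounds} on $\overline B$. Any vector $e$ can be written as $\sum c_js_j$ with $\sum|c_j|^2=|e|_q^2$, so $H_t\le Cq_t$. The product of the eigenvalues of $q_t^{-1}H_t$ is $|\delta|^2_{H_t}e^{v_t}\ge C^{-2}e^{v_t}$. Since each eigenvalue is bounded above, the lower bound follows. The argument for $H$ is the same.
\end{proof}

By Lemma~\ref{lem:compare} and (F3), every sequence $t_i\to0$ has a subsequence along which $H_{t_i}$ converges smoothly on compact subsets of $B\setminus Z$. The limit is a HYM metric $H'$ on $\cF|_{B\setminus Z}$.

\begin{lem}\label{lem:limit}
In case (2), $H'=H$.
\end{lem}

\begin{proof}
Put $\sigma=\sigma(H,H')$. It is subharmonic on $B\setminus Z$, and Lemma~\ref{lem:compare} gives $0\le\sigma\le C+|v_0|$. As $v_0$ is plurisubharmonic, $\sigma\in L^4(B)$.

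We first show that $\sigma$ tends to zero at each $p\in\partial B\setminus Z$. Choose a small ball $V$ around $p$ with $\overline V\cap Z=\emptyset$, and a frame of $\cE$ near $\overline V\times\{0\}$. In this frame $H_t$ and $H$ are HYM metrics on one trivial bundle over $V\cap B$. The subharmonic functions $\sigma(H,H_t)$ are uniformly bounded there, and they tend to zero uniformly on $\overline V\cap\partial B$. Let $u\ge0$ be harmonic on the convex domain $V\cap B$ and continuous on its closure, with $u=1$ on $\partial V\cap\overline B$ and $u(p)=0$. The maximum principle gives $\sigma(H,H_t)\le o(1)+Cu$. Hence $\sigma\le Cu$, which proves the claim.

It follows that the extension of $\sigma$ by zero is subharmonic on $\Omega\setminus Z$. On compact sets, the $\epsilon$-neighborhood $Z_\epsilon$ of $Z$ has volume $O(\epsilon^4)$. Choose cut-off functions $\eta_\epsilon$ which vanish near $Z$, equal one outside $Z_\epsilon$, and satisfy $|\nabla^j\eta_\epsilon|\le C\epsilon^{-j}$ for $j\le2$. Replacing a test function $\varphi$ by $\eta_\epsilon\varphi$ changes the pairing of $\sigma$ with its Laplacian by at most
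$$
 C\epsilon^{-2}\int_{Z_\epsilon}\sigma\le C\epsilon^{-2}\,\epsilon^{3}\,\|\sigma\|_{L^4}\longrightarrow0 .
$$
So $\sigma$ is subharmonic on $\Omega$ in the sense of distributions. It has compact support, hence it vanishes.
\end{proof}

\subsection{The energy bound}

\begin{lem}\label{lem:psh}
For each compact set $L\subset B$ and all small $t\neq0$,
$$
 \int_L\Bigl((\ddb v_t)^2\wedge\omega^{n-2}+(1+|v_t|)\,\ddb v_t\wedge\omega^{n-1}+v_t^2\,\omega^n\Bigr)\le C .
$$
\end{lem}

\begin{proof}
The $v_t$ are plurisubharmonic, nonpositive, and converge outside $Z$. They are therefore bounded in $L^2_{\rm loc}$ (see \cite[Chapter~IV]{Hormander}).

The other two integrands are positive, so we may take $\omega$ Euclidean and work near a point $x\in B$. Choose linear coordinates centered at $x$ such that, near $x$, each coordinate two-plane meets $Z$ at most in $x$. Up to constants, the two integrands are sums, over these planes, of the corresponding integrands on the parallel two-dimensional slices.

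Fix one plane. There is a neighborhood $D\times D'$ of $x$, with $D$ a ball in this plane, such that $\partial D\times\overline{D'}$ misses $Z$. Choose $\zeta\in C_c^\infty(D)$ with $\zeta\ge0$, equal to one except so close to $\partial D$ that $\supp d\zeta\times\overline{D'}$ also misses $Z$. On this last set the $v_t$ are uniformly bounded in $C^2$.

Let $\varphi=v_t(\cdot,w)$ with $w\in D'$, and let $z$ be the coordinate on $D$. By Stokes' theorem,
$$
 \int_D\zeta\,(\ddb\varphi)^2=\int_D\varphi\,\ddb\zeta\wedge\ddb\varphi=O(1).
$$
In the same way $\int_D\zeta\,\ddb\varphi\wedge\ddb|z|^2=O(1)$. Finally,
\begin{align*}
 \int_D\zeta\varphi\,\ddb\varphi\wedge\ddb|z|^2
 &=\int_D|z|^2\,\ddb(\zeta\varphi)\wedge\ddb\varphi\\
 &=\int_D\zeta|z|^2(\ddb\varphi)^2+O(1)=O(1).
\end{align*}
These bounds are uniform in $t$ and $w$. Since $|\varphi|=-\varphi$, integration over $w$ finishes the proof.
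\end{proof}

\begin{lem}\label{lem:energy}
For each compact set $L\subset B$, we have $\int_L|F_{H_t}|^2\le C$.
\end{lem}

\begin{proof}
Fix $t\ne0$ and write $H_t=q_te^{s}$. By Lemma~\ref{lem:compare},
\begin{equation}\label{eq:s}
 |s|\le C(1+|v_t|).
\end{equation}
For $0\le u\le1$, let $\partial_u$ be the $(1,0)$-part of the Chern connection of $q_te^{us}$, and let $\Theta_u$ be $i$ times its curvature. Set
$$
 f_u=\tr(s\Theta_u),\qquad \beta_u=i\tr(\partial_us\wedge\db s).
$$
Since $s$ is self-adjoint for each metric of the path, $\beta_u$ is a semipositive $(1,1)$-form. From $\frac{d}{du}\Theta_u=i\db\partial_us$ and the Bianchi identity we get
$$
 \frac{d}{du}\tr\Theta_u^2=-2\,\ddb f_u,\qquad
 \frac{d}{du}f_u=-\frac12\,\ddb|s|^2+\beta_u .
$$
Integrating in $u$, and using $\Lambda f_1=0$ for the second formula, we obtain
\begin{align}
 \tr\Theta_1^2-\tr\Theta_0^2&=-2\,\ddb\Bigl(f_0+\int_0^1(1-u)\beta_u\,du\Bigr),\label{eq:bc}\\
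 \int_0^1\Lambda\beta_u\,du&=-\Lambda f_0+\frac12\,\Lambda\,\ddb|s|^2.\label{eq:trace}
\end{align}

Choose $\chi,\chi'\in C_c^\infty(B)$ with values in $[0,1]$, such that $\chi=1$ on $L$ and $\chi'=1$ on $\supp\chi$. The HYM equation gives $\tr\Theta_1^2\wedge\omega^{n-2}=-c_n|F_{H_t}|^2\omega^n$ with $c_n>0$. Multiply \eqref{eq:bc} by $\chi\omega^{n-2}$ and integrate by parts. The form $\beta_u$ is bounded by its trace, and this trace is estimated by integrating \eqref{eq:trace} against $\chi'$. The result is
\begin{equation}\label{eq:energy}
 \int_L|F_{H_t}|^2\le C\int_{\supp\chi'}\Bigl(\bigl|\tr\Theta_0^2\wedge\omega^{n-2}\bigr|+|s||\Theta_0|+|s|^2\Bigr).
\end{equation}

As $q_t$ is a quotient of a flat metric, in a unitary frame
$$
 (\Theta_0)_{ac}=i\sum_b\psi_{ab}\wedge\overline{\psi_{cb}}
$$
for a matrix $\psi$ of $(1,0)$-forms. Moreover $\tr\Theta_0=\ddb v_t$. It follows that $|\Theta_0|\le C\Lambda\,\ddb v_t$. Also, $(\ddb v_t)^2\wedge\omega^{n-2}$ is a fixed positive multiple of $\sum|\psi_{ab}\wedge\psi_{cd}|^2\omega^n$. On the other hand, $\tr\Theta_0^2$ is a sum of terms $\pm\psi_{ab}\wedge\psi_{cd}\wedge\overline{\psi_{cb}\wedge\psi_{ad}}$. By the Cauchy--Schwarz inequality,
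$$
 \bigl|\tr\Theta_0^2\wedge\omega^{n-2}\bigr|\le C\,(\ddb v_t)^2\wedge\omega^{n-2}.
$$
Now \eqref{eq:s} and Lemma~\ref{lem:psh} bound the right side of \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
By Lemma~\ref{lem:energy} and Fatou's lemma, any subsequential limit $H'$ has curvature in $L^2_{\rm loc}(B)$. It is admissible by (F4), which proves (1). In case (2) all subsequential limits equal $H$, by Lemma~\ref{lem:limit}. So the whole family converges.

For the last assertion, let $U\Subset B\setminus Z$. Identify $\cE_t|_U$ with $\cF|_U$ by parallel transport in $t$ for a smooth connection on $\cE$. The holomorphic structures and the metrics then converge smoothly. Correcting the identifications by the square root of $H_t^{-1}H$ makes them isometries, under which the Chern connections converge to $A$.
\end{proof}

\section{Every admissible connection is a limit}\label{sec:weak}

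\subsection{Main results}

\begin{thm}[Density of smooth connections]\label{thm:weak}
Let $A$ be an admissible HYM connection of rank $r$ on $\Omega\subset\C^n$, where $n$ and $r$ are arbitrary. Then $A$ is an Uhlenbeck limit of smooth HYM connections of rank $r$ on $B$.
\end{thm}

\begin{rmk}
\begin{itemize}
\item Any local property of the connections which occur as Uhlenbeck limits therefore holds for all admissible HYM connections. For instance, the examples of Li \cite{Li1,Li2} are locally such limits.
\item The rank-two singularities of odd Ext-length, which cannot form at an isolated point \cite{Chen26a,Chen26b}, do form once a curve is allowed to bubble. For the cone over $T\PP^2$, a degeneration of sheaves with this behavior is given in \cite[Section~2]{Chen26a}. That example is the closest precedent for Lemma~\ref{lem:family}.
\end{itemize}
\end{rmk}

\subsection{Proof of Theorem \ref{thm:weak}}
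A reflexive sheaf of rank one is a line bundle, and then $A$ is already smooth. By Theorem~\ref{thm:lift}, it remains to prove the following.

\begin{lem}\label{lem:family}
After shrinking $\Omega$, every reflexive sheaf $\cF$ of rank $r\ge2$ has an approximating family.
\end{lem}

\begin{proof}
We use the following consequence of Sard's theorem. If a vector bundle of rank $\rho$ is generated by a finite-dimensional space of sections, then $\rho+1$ general members of this space generate it outside a set of codimension at least two.

Applying this on $\Omega\setminus\Sing\cF$ gives a map $\cO^{r+1}\to\cF$ which is surjective outside codimension two. Its kernel is reflexive of rank one, hence isomorphic to $\cO$. So the kernel is generated by a vector
$$
 a=(a_0,a_1,\dots,a_r)
$$
of holomorphic functions. This vector is nonzero wherever $\cF$ is locally free and the map is onto, so its zero set has codimension at least two. After a general linear change of the basis $e_0,\dots,e_r$ of $\cO^{r+1}$, the same consequence of Sard's theorem shows that
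$$
 Z=\{a_0=a_1=0\}
$$
has codimension at least two. On $\Omega\setminus Z$, the map $\coker(a)\to\cF$ is a map of reflexive sheaves which is an isomorphism outside codimension two. Hence it is an isomorphism there.

Define $\cE=\coker(b:\cO\to\cO^{r+1})$ on $\Omega\times\Delta$, where
\begin{equation}\label{eq:b}
 b=\bigl(a_0^2,\ a_1^2,\ t+a_0a_1a_2,\ a_0a_1a_3,\ \dots,\ a_0a_1a_r\bigr).
\end{equation}
The zero set of $b$ is exactly $Z\times\{0\}$, so $\cE$ is locally free elsewhere. At $t=0$, the matrix $\operatorname{diag}(a_1,a_0,1,\dots,1)$ sends $b$ to $a_0a_1\cdot a$. It therefore induces a map
$$
 \cE_0\longrightarrow\coker(a).
$$
Where $a_0\ne0$, the image contains $e_1,\dots,e_r$, and these generate $\coker(a)$. The same holds where $a_1\neq0$, with $e_0$ in place of $e_1$. Over $\Omega\setminus Z$ we thus have a surjection between vector bundles of rank $r$, and this is an isomorphism.
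\end{proof}

By Theorem~\ref{thm:lift}(1), the lemma also shows that every reflexive sheaf on $\Omega$ carries an admissible HYM metric over $B$. We use this below.

\section{Limits without bubbling in dimension at most four}\label{sec:low}

\subsection{Main results}

\begin{thm}\label{thm:low}
Let $A$ be an admissible HYM connection on a reflexive sheaf $\cF$ of rank $r$ over $\Omega\subset\C^n$.
\begin{enumerate}
\item If $n\le4$, then $A\oplus\vartheta_k$ is a limit without bubbling on $B$ for some $k\geq0$.
\item If $\hd\cF\le1$ and $r\ge n$, then $A$ itself is a limit without bubbling on $B$. This applies to every $A$ when $n=3$ and $r\ge3$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:sets}
In any dimension, let $W\subset\Omega$ be an analytic set of codimension at least three. Then $W\cap B$ is the singular set of a limit without bubbling.
\end{cor}

\begin{rmk}
\begin{itemize}
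\item The bound $r\ge n$ in (2) is sharp for $n\ge3$. The cone over $T\PP^{n-1}$ has homological dimension one and rank $n-1$. Its link is the bundle associated with $SU(n)\to S^{2n-1}$, which is topologically nontrivial. For $n=3$ this is the obstruction of \cite{Chen26b}.
\item The proof of (1) uses Horrocks' method of removing intermediate cohomology by extensions \cite{Horrocks}. The simplest instance of the family below is the rank-three example in \cite[Section~2]{Chen26a}.
\end{itemize}
\end{rmk}

\subsection{Proof of Theorem \ref{thm:low}}

\begin{lem}\label{lem:monad}
Suppose $n\le4$. After shrinking $\Omega$, there is a complex
$$
 \cO^p\xrightarrow{\ \alpha\ }\cO^m\xrightarrow{\ \beta\ }\cO^{p'}
$$
with middle cohomology $\cF$, such that $\alpha$ is fiberwise injective and $\beta$ is surjective outside $\Sing\cF$.
\end{lem}

\begin{proof}
Choose $p$ global sections generating $\Ext^1(\cF,\cO)$. Since $\Omega$ is Stein, they define an extension
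$$
 0\to\cO^p\to\cG\to\cF\to0
$$
with $\Ext^1(\cG,\cO)=0$. The sheaf $\cG$ is reflexive. Outside $\Sing\cF$, the sequence is an exact sequence of vector bundles.

Reflexivity and $n\le4$ give $\hd\cG\le2$. Take a free resolution $0\to\cP_2\to\cP_1\to\cP_0\to\cG\to0$. Because $\Ext^1(\cG,\cO)=0$, its dual is an exact sequence
$$
 0\to\cG^*\to\cP_0^*\to\cP_1^*\to\cP_2^*\to\Ext^2(\cG,\cO)\to0 .
$$
The last term has homological dimension at most $n\le4$. Hence $\hd\cG^*\le1$, and there is a resolution $0\to\cO^{p'}\to\cO^m\to\cG^*\to0$. Dualizing it presents $\cG$ as the kernel of a map $\beta:\cO^m\to\cO^{p'}$, which is surjective wherever $\cG$ is locally free. Let $\alpha$ be the composite $\cO^p\to\cG\subset\cO^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
(1) On $\Omega\times\Delta$ consider
$$
 \cO^p\xrightarrow{\ \alpha_t\ }\cO^m\oplus\cO^p\oplus\cO^{p'}\xrightarrow{\ \beta_t\ }\cO^{p'},
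$$
where
$$
 \alpha_t(x)=(\alpha x,\,tx,\,0),\qquad \beta_t(y,x,x')=\beta y+tx'.
$$
We have $\beta_t\alpha_t=\beta\alpha=0$. Outside $\Sing\cF\times\{0\}$, the map $\alpha_t$ is fiberwise injective and $\beta_t$ is surjective. So the middle cohomology $\cE$ is locally free there, and its restriction to $(\Omega\setminus\Sing\cF)\times\{0\}$ is $\cF\oplus\cO^{p+p'}$. Thus $\cE$ is an approximating family for this sheaf, with $Z=\Sing\cF$. Apply Theorem~\ref{thm:lift} to the direct sum of $H$ and the flat metric.

(2) Write $\cF=\coker(\alpha:\cO^p\to\cO^{p+r})$, and let $\cE=\coker(\alpha+t\alpha')$ for a constant matrix $\alpha'$. The non-injective matrices have codimension $r+1\ge n+1$. By Sard's theorem, for general $\alpha'$ the locus where $\alpha+t\alpha'$ is not injective has dimension at most zero in $\{t\ne0\}$. This locus is analytic in $\Omega\times\Delta$, so only finitely many of its irreducible components meet a given compact set. After shrinking $\Omega$ and $\Delta$, it therefore equals $\Sing\cF\times\{0\}$. Theorem~\ref{thm:lift} applies again. Finally, reflexive sheaves on a threefold have $\hd\le1$.
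\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sets}]
Let $f=(f_1,\dots,f_m)$ generate the ideal of $W$, and put $\cF=\ker(f:\cO^m\to\cO)$. This sheaf is reflexive. At each point of $W$, the stalk of $\cO_W$ has homological dimension at least three, so $\Sing\cF=W$. The kernel of $(f,t):\cO^{m+1}\to\cO$ is an approximating family for $\cF\oplus\cO$ with $Z=W$. Apply both parts of Theorem~\ref{thm:lift}, the first on a ball slightly larger than $B$.
\end{proof}

\section{A bubbling identity in all ranks, and singularities which force bubbling}\label{sec:high}

\subsection{Main results}
Let $n\ge3$. For a reflexive sheaf $\cF$ on $\Omega$ which is locally free outside $o$, put
$$
 h^q(\cF)=l\bigl(\Ext^q(\cF^*,\cO)\bigr),\qquad 1\le q\le n-2 .
$$
These numbers do not change when a free summand is added. In rank two on a threefold, $h^1(\cF)$ is the Ext-length appearing in \eqref{eq:chen}.

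\begin{thm}[Bubbling identity]\label{thm:identity}
Suppose that an admissible HYM connection on $\cF\oplus\cO^k$ is a limit without bubbling on some ball around $o$. Then there are integers $a_1,\dots,a_{n-1}\ge0$ with
\begin{equation}\label{eq:identity}
 h^q(\cF)=a_q+a_{q+1},\qquad 1\le q\le n-2 .
\end{equation}
In particular, $h^q(\cF)\le h^{q-1}(\cF)+h^{q+1}(\cF)$ for $2\le q\le n-3$.

The same conclusion holds if one only assumes that the $\db$-operators of some holomorphic bundles on a ball converge uniformly to that of $\cF\oplus\cO^k$, under smooth identifications, along one sphere centered at $o$ inside this ball.
\end{thm}

To see that the identity is sharp, let $\cL_p=\bigwedge^p\cO^n$, and let $\iota:\cL_p\to\cL_{p-1}$ be the Koszul differential of $(z_1,\dots,z_n)$. Set
$$
 \cK_0=\cO,\qquad \cK_p=\ker(\iota:\cL_p\to\cL_{p-1})\quad(1\le p\le n-1).
$$
Thus $\cK_p$ is the reflexive cone over $\Omega^p_{\PP^{n-1}}$, and $\cK_{n-1}\cong\cO$. For the Euclidean metric, $\cK_p$ carries a conical HYM connection induced by the Fubini--Study metric.

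\begin{thm}\label{thm:koszul}
Let $A$ be any admissible HYM connection on $\cF=\bigoplus_{q=1}^{n-2}\cK_q^{\oplus h_q}$. Then $A\oplus\vartheta_k$ is a limit without bubbling on $B$ for some $k$ if and only if there are integers $a_1,\dots,a_{n-1}\ge0$ with $h_q=a_q+a_{q+1}$ for all $q$.
\end{thm}

\begin{cor}\label{cor:high}
For every $n\ge5$ there is an admissible HYM connection $A$ of rank six on a ball in $\C^n$ with the following property: for no $k$ is $A\oplus\vartheta_k$ a limit without bubbling, on any ball around $o$. For $n=5$ one may take any admissible HYM connection on the cone $\cK_2$ over $\Omega^2_{\PP^4}$.
\end{cor}

\begin{rmk}
\begin{itemize}
\item The link of this cone is a bundle of rank six on $S^9$. It is trivial, since $\pi_8(U(6))=0$. By Theorem~\ref{thm:weak} the connection is a limit of smooth ones, and by Corollary~\ref{cor:high} every approximating sequence loses energy. This contrasts with Sobolev maps from a ball, for which strong approximation by smooth maps is governed by a homotopy group \cite{Bethuel}.
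\item For $n\le4$, equation \eqref{eq:identity} can always be solved, in agreement with Theorem~\ref{thm:low}. Chen's identity \eqref{eq:chen} has the shape of \eqref{eq:identity} with $n=3$ and $a_1=a_2$.
\item The $a_q$ will count small eigenvalues of the Kohn Laplacian. The use of Kohn--Rossi cohomology to detect interior singularities goes back to \cite{KR,Yau}.
\end{itemize}
\end{rmk}

\subsection{Cohomology on a sphere}
Let $M\subset\Omega$ be a round sphere centered at $o$. For a holomorphic bundle $V$ near $M$, let $H_b^q(V)$ be the cohomology of the complex of $L^2$ tangential $(0,q)$-forms $u$ on $M$, with values in $V$, such that $\db_bu\in L^2$. A short exact sequence of such bundles gives a long exact sequence, because a smooth splitting preserves these spaces of forms. We use two classical facts.

\begin{enumerate}
\item[(K1)] Let $1\le q\le n-2$. The Kohn Laplacian $\Box_b$ on $V$-valued $(0,q)$-forms has discrete spectrum and smooth eigenforms, and its kernel is isomorphic to $H^q_b(V)$. This is Kohn's subelliptic estimate \cite[Chapter~V]{FK}; the twisting by $V$ contributes only terms of lower order.
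\item[(K2)] $H^q_b(\cO)=0$ for $1\le q\le n-2$, and $H_b^0(\cO)$ is the Hardy space $\cH$ of the ball bounded by $M$ \cite{Folland}.
\end{enumerate}

\begin{lem}\label{lem:KR}
For $1\le q\le n-2$, we have $\dim H_b^q(\cF)=h^q(\cF)$.
\end{lem}

\begin{proof}
Let $R$ be the ring of functions holomorphic near the closed ball bounded by $M$. Dualizing a finite free resolution of $\cF^*$ gives a complex $P^0\to P^1\to\cdots$ of free $R$-modules. By Cartan's Theorem~B, its cohomology in degree $q\ge1$ is $\Ext^q(\cF^*,\cO)_o$.

Near $M$, the corresponding sequence $0\to\cF\to P^0\to P^1\to\cdots$ is an exact sequence of vector bundles. Breaking it into short exact sequences and using (K2), we find
$$
 H^q_b(\cF)\cong H^q(P^\bullet\otimes_R\cH),\qquad 1\le q\le n-2 .
$$

The groups $\operatorname{Tor}^R_j(\C,\cH)$ are the Koszul homology of $z_1,\dots,z_n$ on $\cH$. View the Koszul complex as holomorphic forms, with $\iota$ the contraction by the Euler field. On $p$-forms whose coefficients are homogeneous of degree $m$, we have $d\iota+\iota d=m+p$. Homogeneous components are orthogonal in $\cH$, and $\|\partial_jf\|\le Cm\|f\|$ for $f$ homogeneous of degree $m$. So $(m+p)^{-1}d$, defined to be zero when $m+p=0$, is a bounded homotopy. It follows that $\C\otimes_R\cH=\C$ and that the higher Tor groups vanish. By induction on the length, if $T$ is a finite-length module supported at $o$, then $T\otimes_R\cH$ has the same length as $T$ and $\operatorname{Tor}_j^R(T,\cH)=0$ for $j>0$.

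Now use the spectral sequence with terms $\operatorname{Tor}_j^R(H^q(P^\bullet),\cH)$, placed in total degree $q-j$. The module $H^0(P^\bullet)$ contributes only in degrees at most zero. Therefore
$$
 H^q(P^\bullet\otimes_R\cH)\cong H^q(P^\bullet)\otimes_R\cH\qquad(q\ge1),
$$
and the right side has dimension $h^q(\cF)$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:identity}]
It suffices to prove the last assertion. We absorb $\cO^k$ into $\cF$. Let $M$ be the given sphere, fix a smooth metric on $\cF|_M$, and let $D$ be the operator $\db_b$ of $\cF$. The approximating bundles $E_i$ give operators
$$
 D_i=D+\alpha_i,\qquad D_i^2=0,\qquad \|\alpha_i\|_{C^0}\to0,
$$
on the same spaces of forms. Let $\Box$ and $\Box_i$ be the corresponding Laplacians. Their quadratic forms $Q(u)=\|Du\|^2+\|D^*u\|^2$ and $Q_i(u)$ have the same domain, and
$$
 \bigl|Q_i(u)^{1/2}-Q(u)^{1/2}\bigr|\le C\|\alpha_i\|_{C^0}\|u\| .
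$$

Let $\lambda$ be the least positive eigenvalue of $\Box$ in degrees $1,\dots,n-2$. For $q$ in this range, let $V^q$ be the sum of the eigenspaces of $\Box_i$ in degree $q$ with eigenvalue less than $\lambda/4$. By (K1), Lemma~\ref{lem:KR} and the min--max principle, we can fix $i$ so large that
$$
 \dim V^q=h^q(\cF),\qquad 1\le q\le n-2 .
$$

The bundle $E_i$ is holomorphically trivial on the ball. By (K1) and (K2), $\Box_i$ has no kernel in these degrees. An eigenform $u$ with eigenvalue $\mu>0$ can be written as
$$
 u=\mu^{-1}D_iD_i^*u+\mu^{-1}D_i^*D_iu ,
$$
and the two summands are orthogonal and lie in the same eigenspace. Thus $V^q=V^q_{\rm ex}\oplus V^q_{\rm co}$, the sum of an exact and a coexact part. Since $D_i$ and $D_i^*$ commute with $\Box_i$, the operator $D_i$ maps $V^q_{\rm co}$ isomorphically onto $V^{q+1}_{\rm ex}$ for $1\le q\le n-3$. Hence the definitions
$$
 a_q=\dim V^q_{\rm ex},\qquad a_{q+1}=\dim V^q_{\rm co}\qquad(1\le q\le n-2)
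$$
are consistent, and they give \eqref{eq:identity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:koszul}]
For $1\le p\le n-2$, exactness of the dual Koszul complex shows that
$$
 0\to\cL_0^*\to\dots\to\cL_p^*\to\cK_p^*\to0
$$
is a free resolution. Dualizing back gives $\cL_p\to\dots\to\cL_0$, so
\begin{equation}\label{eq:hK}
 h^p(\cK_p)=1,\qquad h^q(\cK_p)=0\quad(q\ne p).
\end{equation}
Thus $h^q(\cF)=h_q$, and the condition is necessary by Theorem~\ref{thm:identity}.

For the converse, let $1\le p\le n-1$ and define a sheaf on $\Omega\times\Delta$ by
$$
 \cE^{(p)}=\ker\bigl(\cL_p\oplus\cK_{p-1}\to\cK_{p-1}\bigr),\qquad (x,y)\mapsto\iota x-ty .
$$
Over $t\neq0$ it projects isomorphically onto $\cL_p$. Over $(\Omega\setminus\{o\})\times\Delta$ it is the kernel of a surjection of vector bundles, and its restriction to $t=0$ there is $\cK_p\oplus\cK_{p-1}$. Hence $\bigoplus_p(\cE^{(p)})^{\oplus a_p}$ is an approximating family, with $Z=\{o\}$, for
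$$
 \cO^{a_1+a_{n-1}}\oplus\bigoplus_{q=1}^{n-2}\cK_q^{\oplus(a_q+a_{q+1})}=\cF\oplus\cO^{a_1+a_{n-1}} .
$$
Theorem~\ref{thm:lift} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:high}]
On $\C^5$, the sheaf $\cK_2$ has rank six, and $(h^1,h^2,h^3)=(0,1,0)$ by \eqref{eq:hK}. This violates $h^2\le h^1+h^3$, which settles the case $n=5$.

For $n>5$, pull $\cK_2$ back by the projection $\C^5\times\C^{n-5}\to\C^5$. The result is a reflexive sheaf with singular set $\{0\}\times\C^{n-5}$. By Section~\ref{sec:weak}, it carries an admissible HYM connection $A$ on a ball. Suppose that $A\oplus\vartheta_k$ were a limit without bubbling. Restricting the approximating bundles to $\C^5\times\{0\}$ gives holomorphic bundles on a ball in $\C^5$ which converge to $\cK_2\oplus\cO^k$ along a sphere. This contradicts the last assertion of Theorem~\ref{thm:identity}.
\end{proof}

\end{document}
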